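\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}{Question}
\newenvironment{defin}{\medskip\noindent{\sc Definition}.}{\medskip}
\newenvironment{demo}{\medskip\noindent{\sc Proof}\ }{\hfill$\square$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\SL}{\widetilde{SL}_2}

\begin{document}
\title{In dimension three, no distortion implies a length metric without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed orientable $3$-manifold carries a length metric without conjugate points if and only if it is aspherical and is modelled neither on Nil nor on Sol. The metric can be chosen to be a continuous Finsler metric that is as close to a Riemannian one as we wish. This applies to all the non-geometric graph manifolds and to all the $\SL$-manifolds. In particular, the virtual splitting of centralizers, known for smooth metrics without conjugate points, fails for length metrics.
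\end{abstract}

\tableofcontents

\section{Introduction}
A compact length space has {\em no conjugate points} when any two points of its universal cover are joined by exactly one geodesic\footnote{A geodesic is only required to be locally shortest. Definitions are given in section \ref{S2}.}. For a smooth Riemannian metric this is the usual notion. General length spaces are the setting of \cite{Leb} and \cite{Dib}. The basic problem is to decide which closed manifolds carry such a metric.

Two obstructions are known beyond asphericity. The first one is that abelian subgroups of the fundamental group are undistorted. This is due to Croke and Schroeder \cite{CS} for analytic metrics, and to Kleiner (unpublished) and Lebedeva \cite{Leb} without that assumption. The second one was found by Ivanov and Kapovitch \cite{IK} for $C^\infty$ metrics: every centralizer virtually splits. They point out that the arguments of Kleiner and Lebedeva do not give this second property.

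In dimension three, the main source of examples is nonpositive curvature. Many graph manifolds have no nonpositively curved metric (see \cite{Lee}, \cite{KL}, \cite{BS}), and these manifolds were proposed in \cite{IK} as the test case of the problem; see also \cite{BM}. Recently, a smooth metric without conjugate points was built on one of them \cite{OAI}. Here we give the complete answer for length metrics.

\begin{thm}\label{T1}
For a closed, connected and orientable $3$-manifold $M$, the following three properties are equivalent:
\begin{enumerate}
\item $M$ carries a length metric without conjugate points;
\item $M$ is aspherical and the cyclic subgroups of $\pi_1(M)$ are undistorted;
\item $M$ is aspherical and is modelled neither on Nil nor on Sol.
\end{enumerate}
When they hold, for every $\delta\in(0,1)$ we can choose the metric in 1 to be a continuous reversible Finsler metric $F$ such that:
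\begin{enumerate}
\item[$\bullet$] the norms $F_{|T_pM}$ are strictly convex, and $F$ is $C^\infty$ outside a closed subset of $TM$ whose trace on each $T_pM$ is contained in a line;
\item[$\bullet$] $|v|_G\leq F(v)\leq(1+2\delta)|v|_G$ for some smooth Riemannian metric $G$.
\end{enumerate}
\end{thm}

So the gluing data of a graph manifold, which govern the existence of a nonpositively curved metric, play no role here. Neither does the Euler number of a Seifert manifold with hyperbolic base. For instance, the mapping torus of a Dehn twist of a closed surface of genus $2$ and the unit tangent bundle of this surface both carry metrics without conjugate points.

Ivanov and Kapovitch expect a quadratic isoperimetric inequality in the absence of conjugate points. In our setting this inequality is an exact criterion.

\begin{cor}\label{C2}
A closed, orientable and aspherical $3$-manifold carries a length metric without conjugate points if and only if the Dehn function of its fundamental group is at most quadratic.
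\end{cor}

We also find that the second obstruction really needs some smoothness.

\begin{cor}\label{C3}
For every $n\geq3$, there is a closed $n$-manifold that carries a continuous Finsler metric without conjugate points, and whose fundamental group has a non-trivial central element $\gamma$ that does not virtually split off. This manifold has no $C^\infty$ Riemannian metric without conjugate points.
\end{cor}

The construction is as follows. In each Seifert piece we give the unit ball a conical point in the direction of the fibers. A horizontal displacement then has a first order cost, even along an almost vertical path, and this cost pays for the curvature of an arbitrary connection. That a bounded Euler class is coarsely negligible is an old idea (see \cite{Ger}), and non-smooth metrics are used in a similar spirit in the theory of injective spaces \cite{Hae}, where geodesics are far from unique. The difficulty here is to switch the conical point off before the boundary of the piece without creating a second geodesic. We do this by describing the norm through a family of nonpositively curved metrics on the base, indexed by the momentum along the fiber. The convex modification of cusps that we use is classical, see for example \cite{Lee}.

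Theorem \ref{T1} is not a classification of the manifolds with a {\em smooth} metric without conjugate points. By corollary \ref{C3}, that classification is different, and our method does not give it. In particular we do not answer:

\begin{ques}
Does the mapping torus of a Dehn twist of a closed surface of genus $2$ carry a smooth Riemannian metric without conjugate points?
\end{ques}

\section{An overview of length metrics, $3$-manifolds and magnetic geodesics}\label{S2}

\subsection{Length metrics}
A length metric on a closed manifold $M$ is always assumed to induce the topology of $M$. It lifts to a proper length metric $d$ on the universal cover $X$, so any two points of $X$ are joined by a shortest path. A {\em geodesic} is a path parametrized by arc length that is shortest near each value of its parameter. If there are no conjugate points, every geodesic of $X$ is therefore a shortest path.

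A {\em continuous reversible Finsler metric} is a continuous function $F:TM\to\R$ whose restriction to each tangent space is a norm. It defines a length metric, for which the length of a Lipschitz path $c$ is $\ell(c)=\int F(\dot c)$.

An element $\gamma$ of infinite order is {\em undistorted} if the word length of $\gamma^n$ grows linearly. It {\em virtually splits off} if its centralizer has a finite index subgroup $\langle\gamma\rangle\times\Gamma'$.

\subsection{The geometric decomposition}\label{S22}
Let $M$ be a closed, orientable and aspherical $3$-manifold. By the geometrization theorem (see \cite[Chapter 1]{AFW}), there are two possibilities.
\begin{enumerate}
\item[$\bullet$] $M$ is modelled on one of $\R^3$, $\Hy^3$, $\Hy^2\times\R$, $\SL$, Nil, Sol.
\item[$\bullet$] $M$ can be cut along a non-empty finite family of incompressible two-sided tori and one-sided Klein bottles, so that the interior of each piece has a complete finite volume structure modelled on $\Hy^3$ or $\Hy^2\times\R$.
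\end{enumerate}
In the second case, if one piece at least is hyperbolic, then $M$ has a smooth metric of nonpositive curvature; this is a theorem of Leeb \cite{Lee}. If no piece is hyperbolic, we call $M$ a {\em graph manifold}. Each piece is then a Seifert manifold, obtained by truncating the cusps of a quotient of $\Hy^2\times\R$, and its boundary tori have natural affine structures. We recover $M$ by identifying some of these tori in pairs and by dividing each of the others by a free involution. All these gluing maps can be taken affine.

The group of isometries of $\SL=\Hy^2\times\R$ permutes the fibers $\{x\}\times\R$ and acts on $\Hy^2$ by isometries. It preserves up to sign a form $dt+\eta_0$, where $d\eta_0$ is the hyperbolic area form (see \cite{Sco}).

\subsection{Magnetic geodesics on a surface}
Let $(\Sigma,g)$ be a complete and simply connected Riemannian surface with curvature $K$, and let $\eta$ be a $1$-form with $d\eta=\beta\,dA$. We put
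$$A(x)=\int\big(|\dot x|_g+\eta(\dot x)\big),\qquad D(x_0,x_1)=\inf\{A(x);\ x\text{ joins }x_0\text{ to }x_1\}.$$
The regular critical curves of $A$ are the {\em magnetic geodesics}. They are the oriented curves whose geodesic curvature is $\beta$, with a suitable sign convention. Adding an exact form to $\eta$ does not change them, and changes $A$ and $D$ only by endpoint terms. The next statement gathers classical facts.

\begin{prop}\label{P4}
Assume that $K+\beta^2+|\nabla\beta|\leq0$ and that $d\eta$ has a primitive of norm at most $\frac12$.
\begin{enumerate}
\item Magnetic geodesics are injective. Two distinct points are joined by exactly one of them, which is the only minimizer of $A$ up to parametrization. It depends smoothly on its endpoints, and on any parameter on which $(g,\eta)$ depends smoothly while satisfying the assumptions.
\item Let $\Lambda$, $\Lambda'$ be disjoint geodesic lines, parametrized with constant speed, near which $\eta$ vanishes. Then $D$ is convex on $\Lambda\times\Lambda'$.
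\item If $\eta$ vanishes near a geodesic line $\Lambda$ and $x_0\notin\Lambda$, then $D(x_0,\cdot)$ and $D(\cdot,x_0)$ are strictly convex on $\Lambda$.
\end{enumerate}
\end{prop}

\begin{demo}
Consider a variation of a unit speed magnetic geodesic, and let $f$ be the component of the variation field along the unit normal $\nu$. Assume that each endpoint is fixed, or moves with constant speed on a geodesic line near which $\eta=0$. The second derivative of $A$ is then
\begin{equation}\label{E1}
\int\Big(f'^2-(K+\beta^2\pm\partial_\nu\beta)f^2\Big)\ \geq\ \int f'^2 ,
\end{equation}
where the sign depends on the orientation conventions. Indeed, $A$ does not depend on the parametrization, so we may take the variation normal except near the moving endpoints. Near these endpoints we are computing the usual second variation of length, whose boundary term vanishes because the endpoints move on geodesics.

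For 1 we may assume $|\eta|\leq\frac12$. Then $R=|\cdot|_g+\eta$ is a complete smooth Finsler (Randers) metric, and it has no conjugate points by (\ref{E1}). So its exponential map at any point is a local diffeomorphism. By the Gauss lemma, when a path is lifted through this map, the $R$-norm of the lift increases at most by the $R$-length of the path. Hence paths can be lifted, and the exponential map is a covering, thus a bijection. Minimizers exist and are geodesics of $R$. This gives 1, the smooth dependence coming from the implicit function theorem.

For 2 and 3, apply (\ref{E1}) to the family of minimizers. In case 3 the minimizer is transverse to $\Lambda$, because $\Lambda$ is itself a magnetic geodesic for both orientations and does not contain $x_0$. So $f$ vanishes at one end and not at the other, and (\ref{E1}) is positive.
\end{demo}

\section{Proof of theorem \ref{T1}}
We first deal with the easy implications. The argument is the one of \cite{CS} and \cite{Leb}: a shortest loop in a free homotopy class closes up as a geodesic, so all its iterates are minimizing.

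\begin{prop}
We have $1\Rightarrow2\Rightarrow3$.
\end{prop}

\begin{demo}
Assume 1. By uniqueness and the Arzel\`a--Ascoli theorem, the geodesic between two points of $X$ depends continuously on them. So $X$ is contractible.

Let $\gamma\neq1$ be a deck transformation. Since the action is proper and cocompact, $z\mapsto d(z,\gamma z)$ reaches its minimum $\tau>0$ at some point $z_0$. Let $c$ be the concatenation of the translates by the $\gamma^j$ of the geodesic from $z_0$ to $\gamma z_0$. An arc of $c$ of length $\tau$ joins a point to its image by $\gamma$, so it is shortest. Hence $c$ is a geodesic, and $d(z_0,\gamma^nz_0)=n\tau$ for $n\geq 0$. By the \v Svarc--Milnor lemma, $\gamma$ is undistorted.

Finally, the lattices of Nil and Sol contain distorted elements.
\end{demo}

The rest of the section proves $3\Rightarrow1$, with the additional properties of $F$. A Riemannian metric of nonpositive curvature has no conjugate points. So, by subsection \ref{S22}, we may assume that $M$ is a graph manifold or is modelled on $\SL$. In the latter case $M$ is regarded as a single piece without cusps. We fix $\delta\in(0,1)$ and denote the hyperbolic metric of $\Hy^2$ by $g_H$.

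\medskip
\noindent{\bf The connections.} Suppose that $M$ is a graph manifold. In each piece, we normalize the coordinate $t$ of $\Hy^2\times\R$ so that the regular fiber has length $1$.

On each boundary torus we choose a flat metric $Q$, compatible with the affine structure, for which the fiber has length $1$. We can do this so that the gluing maps are isometries. If two tori are identified, we take a metric for which the two fibers have length $1$; they are either equal up to sign or independent. If a torus is divided by an involution, we take an invariant metric and rescale it.

For each cusp we choose a half-plane model $\{(z,y);\ y>0\}$ of $\Hy^2$ in which the cusp is $y=\infty$. We arrange that the horoballs $\{y\geq1\}$ and their translates are pairwise disjoint. The stabilizer of the cusp acts by translations in $(z,t)$, and
$$Q=m^2dz^2+(dt+\kappa\,dz)^2$$
for some constants $m>0$ and $\kappa$. Let $\chi$ be a smooth function equal to $0$ for $y\leq1$ and to $1$ for $y\geq2$. We put $\eta_0=\kappa\chi(y)\,dz$ in this horoball. We transport the form $dt+\eta_0$, up to sign, to the translates of the horoball by the group of the piece, and put $\eta_0=0$ outside all the horoballs.

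In the $\SL$ case, $\eta_0$ is the form of subsection \ref{S22}. In both cases the group of the piece preserves $dt+\eta_0$ up to sign, and $d\eta_0=b\,dA_H$ with $b$ and $\nabla b$ bounded. We choose $\varepsilon>0$ such that, for all pieces and all cusps,
\begin{equation}\label{E2}
\varepsilon\sup|b|\leq\frac\delta3,\qquad\varepsilon\sup|\nabla b|\leq\frac\delta2,\qquad u:=\varepsilon m<\frac16 .
\end{equation}
Let $\theta=\varepsilon(dt+\eta_0)$. From now on we write $t$ for $\varepsilon t$, so that $\theta=dt+\eta$ with $\eta=\varepsilon\eta_0$. We will freely change the gauge, that is, replace $(t,\eta)$ by $(t+\psi,\eta-d\psi)$ for a function $\psi$ on $\Hy^2$. This does not affect $\theta$.

\medskip
\noindent{\bf The metrics on the base.}

\begin{prop}\label{P6}
For each piece, there are a smooth Riemannian metric $g$ and a smooth nonnegative quadratic form $k$ on $\Hy^2$, both invariant under the group of the piece, such that:
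\begin{enumerate}
\item $g=g_H$ and $k=\delta^2g_H$ outside the horoballs $\{y>6\}$;
\item in each cusp there is $Y>6$ such that $g=u^2(dy^2+dz^2)$ and $k=0$ for $y\geq8Y$;
\item $k\leq\delta^2g$;
\item for every $\sigma>0$, the metric $k+\sigma g$ is complete and has nonpositive curvature.
\end{enumerate}
\end{prop}

\begin{demo}
We only have to work in one cusp. Choose a smooth nonincreasing function $\zeta$, equal to $1$ on $[1,6]$ and to $0$ on some half-line $[Y,\infty)$, such that
$$w(y)=\exp\Big(-\int_1^y\frac{\zeta(r)}r\,dr\Big)$$
equals $u$ for $y\geq Y$. This is possible because $u<\frac16$. The function $\log w$ is convex, and $w\geq1/y$.

Next choose a smooth convex nonincreasing function $\phi$ with $\phi(\tau)=e^{-\tau}$ for $\tau\leq\log Y$ and $\phi(\tau)=0$ for $\tau\geq\log Y+2$. Such a function exists because the tangent line at $\log Y$ vanishes at $\log Y+1$. Put
$$a_1(y)=-\delta\phi'(\log y),\qquad a_2(y)=\delta\phi(\log y),$$
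$$g=w^2(dy^2+dz^2),\qquad k=a_1^2\,dy^2+a_2^2\,dz^2 .$$
The functions $a_1$ and $a_2$ are nonnegative and nonincreasing, they equal $\delta/y$ for $y\leq Y$, and $a_2'=-a_1/y$.

Items 1 and 2 are clear, and so is completeness. For 3, note that $a_i=\delta/y\leq\delta w$ when $y\leq Y$, and that $a_i\leq\delta/Y\leq\delta u$ when $y\geq Y$.

For $y\leq Y$, we have $k+\sigma g=(\delta^2y^{-2}+\sigma w^2)(dy^2+dz^2)$. The conformal factor is a sum of log-convex functions of $y$. So it is log-convex, and the curvature is nonpositive.

For $y\geq Y$, we have $k+\sigma g=A_1^2dy^2+A_2^2dz^2$ with $A_i=\sqrt{a_i^2+\sigma u^2}$. The curvature is $-(A_1A_2)^{-1}(A_2'/A_1)'$, and
$$\frac{A_2'}{A_1}=-\frac{a_1}{A_1}\cdot\frac{a_2}{A_2}\cdot\frac1y .$$
The three factors are nonnegative and nonincreasing. So $A_2'/A_1$ is nondecreasing, and the curvature is nonpositive.
\end{demo}

\noindent{\bf The Finsler metric.} For $\lambda\in[-1,1]$ we write $s=\sqrt{1-\lambda^2}$ and
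$$g_\lambda=(1+s)k+s^2g .$$
We denote by $|\cdot|_\lambda$ the corresponding seminorm. If $v$ is tangent to $\Hy^2\times\R$ and $h$ is its projection to $\Hy^2$, we define
$$F(v)=\max_{|\lambda|\leq1}\big(\lambda\,\theta(v)+|h|_\lambda\big).$$
This is a continuous reversible Finsler metric. It does not depend on the sign of $\theta$, so it is invariant under the group of the piece. Let $G=g+\theta^2$.

\begin{prop}\label{P7}
\begin{enumerate}
\item We have $|v|_G\leq F(v)\leq(1+2\delta)|v|_G$, and $F=|\cdot|_G$ where $k=0$.
\item If $h\neq0$ and $|\lambda|<1$, then $-\partial_\lambda|h|_\lambda$ has the sign of $\lambda$ and
\begin{equation}\label{E3}
\big|\partial_\lambda|h|_\lambda\big|\geq\frac{|\lambda|}{2\sqrt s}\,|h|_g .
\end{equation}
\item If $h\neq0$, the maximum defining $F(v)$ is reached at a single $\lambda$. It belongs to $(-1,1)$ and is characterized by $\theta(v)=-\partial_\lambda|h|_\lambda$.
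\item $F$ is smooth on $\{h\neq0\}$, and its norms are strictly convex.
\end{enumerate}
\end{prop}

\begin{demo}
Item 1 follows from $s|h|_g\leq|h|_\lambda\leq s|h|_g+\sqrt2\,|h|_k$ and $k\leq\delta^2g$.

For 2, we compute
$$-\partial_\lambda|h|_\lambda=\frac{\lambda E}{2|h|_\lambda},\qquad\text{where } E=\frac{|h|_k^2}s+2|h|_g^2 .$$
Both $\sqrt{2/s}\,|h|_k|h|_g$ and $\sqrt s\,|h|_g^2$ are at most $E/2$. Hence $|h|_\lambda|h|_g/\sqrt s\leq E$, which is (\ref{E3}).

The functions $s$ and $s^2$ have negative second derivatives in $\lambda$. So the same holds for $|h|_\lambda^2$, and then for $|h|_\lambda$. Together with (\ref{E3}) this gives 3. The smoothness of $F$ follows from the implicit function theorem.

Finally, suppose that $F(v+v')=F(v)+F(v')$ with $v,v'\neq0$. A maximizing $\lambda$ for $v+v'$ is maximizing for $v$ and for $v'$. If $|\lambda|=1$, both vectors are vertical by 3, and point in the same direction. If $|\lambda|<1$, their projections are non-zero and positively proportional, and by 3 so are $v$ and $v'$.
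\end{demo}

We now truncate each cusp at $y=10Y$. Near the boundary, $F$ is the flat Riemannian product of an interval with the torus $(\T^2,\varepsilon^2Q)$. The gluing maps are isometries of these tori. So $F$ and $G$ are defined on $M$, and they are flat and equal near the cutting surfaces. By proposition \ref{P7}, $F$ has the two properties listed in the theorem. It remains to show that it has no conjugate points.

\medskip
\noindent{\bf The geodesics of one piece.}

\begin{prop}\label{P8}
For $|\lambda|<1$, the form $d\eta$ has a primitive of $g_\lambda$-norm at most $\frac12$, and the pair $(g_\lambda,\lambda\eta)$ satisfies the assumptions of proposition \ref{P4}.
\end{prop}

\begin{demo}
By proposition \ref{P6}, $g_\lambda$ is complete with curvature $K\leq0$. The support of $d\eta$ avoids the horoballs $\{y>2\}$. So on the hyperbolic $1$-neighbourhood of this support, we have $g_\lambda=\rho^2g_H$ with $\rho^2=(1+s)\delta^2+s^2\geq\delta^2$. There $K=-\rho^{-2}$, and $d\eta=\beta_0\,dA_{g_\lambda}$ with $\beta_0=\varepsilon b/\rho^2$. By (\ref{E2}),
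$$|\beta_0|\leq\frac1{3\rho},\qquad|\nabla\beta_0|_{g_\lambda}\leq\frac1{2\rho^2}.$$
Thus $\beta=\lambda\beta_0$ satisfies $K+\beta^2+|\nabla\beta|\leq0$ everywhere.

Write $g_\lambda=dr^2+J^2d\varphi^2$ in polar coordinates about some point. The Poincar\'e lemma gives the smooth primitive $\big(\int_0^r\beta_0J\,dr\big)d\varphi$ of $d\eta$. The function $U=\partial_rJ/J$ is nonnegative and satisfies $\partial_rU=-K-U^2$. At a point of the support of $\beta_0$, the last $\min(r,\rho)$ units of the radial geodesic lie in the region where $K=-\rho^{-2}$. Therefore $U\geq\tanh(1)/\rho$ at this point. We deduce that everywhere
$$|\beta_0|J\leq\frac{\partial_rJ}{3\tanh1}\leq\frac12\,\partial_rJ .$$
After integration, the norm of our primitive is at most $\frac12$.
\end{demo}

Let $D_\lambda$ be the function $D$ associated with $(g_\lambda,\lambda\eta)$. For points $p,q$ of $\Hy^2\times\R$ with projections $x(p),x(q)$, we put
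$$\Phi_\lambda(p,q)=\lambda\big(t(q)-t(p)\big)+D_\lambda\big(x(p),x(q)\big).$$
This quantity does not depend on the gauge.

\begin{defin}
Let $c=(x,t)$ be a path of $\Hy^2\times\R$ parametrized by $F$-arc length. For $|\lambda|<1$, it is a {\em $\lambda$-extremal} if $x$ is a magnetic geodesic of $(g_\lambda,\lambda\eta)$ and $\theta(\dot c)=-\partial_\lambda|\dot x|_\lambda$. It is an {\em extremal} if it is a $\lambda$-extremal for some $\lambda$, or a vertical segment.
\end{defin}

A $\lambda$-extremal is nowhere vertical, and its velocity at any time determines $\lambda$ by proposition \ref{P7}. So an extremal is determined by its velocity at one time, and a path that is locally an extremal is an extremal. In the flat regions $\{y\geq8Y\}$ the extremals are the straight lines, and a $\lambda$-extremal satisfies $|\dot x|_g=s$ and $\theta(\dot c)=\lambda$.

\begin{prop}\label{P9}
\begin{enumerate}
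\item If $|\lambda|<1$, every path $c$ from $p$ to $q$, parametrized by arc length, satisfies $\ell(c)\geq\Phi_\lambda(p,q)$. When $x(p)\neq x(q)$, equality holds if and only if $c$ is a $\lambda$-extremal.
\item Two points of $\Hy^2\times\R$ are joined by exactly one extremal, and it is the only shortest path between them.
\item If the two points belong to the truncated piece, so does this extremal.
\end{enumerate}
\end{prop}

\begin{demo}
By the definition of $F$,
$$\ell(c)\geq\lambda\big(t(q)-t(p)\big)+\int\big(|\dot x|_\lambda+\lambda\eta(\dot x)\big)\geq\Phi_\lambda(p,q).$$
The first inequality is an equality exactly when $\lambda$ is maximizing for $\dot c$ almost everywhere. The second one is an equality exactly when $x$ runs along the magnetic geodesic. This gives 1.

Assume that $x(p)\neq x(q)$. Let $x_\lambda$ be the magnetic geodesic from $x(p)$ to $x(q)$. The increment of $t$ along the $\lambda$-extremal above $x_\lambda$ is
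$$\Delta(\lambda)=\int\big(-\partial_\lambda|h|_\lambda-\eta(h)\big)_{|h=\dot x_\lambda},$$
a continuous function of $\lambda\in(-1,1)$. Take as a gauge the primitive given by proposition \ref{P8} for $\lambda=0$. As $2k+g\leq3g$, we then have $|\eta(h)|\leq|h|_g$. The $g$-length of $x_\lambda$ is at least the $g$-distance between its endpoints. So (\ref{E3}) shows that $\Delta(\lambda)\to\pm\infty$ as $\lambda\to\pm1$.

Hence $\Delta(\lambda)=t(q)-t(p)$ for some $\lambda$, and a $\lambda$-extremal joins $p$ to $q$. By 1, every extremal from $p$ to $q$ is shortest, and every shortest path from $p$ to $q$ is this $\lambda$-extremal.

Assume now that $x(p)=x(q)$ and $p\neq q$. Magnetic geodesics are injective, so the vertical segment is the only extremal from $p$ to $q$. Let $c:[0,L]\to\Hy^2\times\R$ be a shortest path from $p$ to $q$; it exists because $F$ is complete. Suppose that $x(\tau)\neq x(0)$ for some $\tau$. By the previous case, $c_{|[0,\tau]}$ and $c_{|[\tau,L]}$ are extremals with injective projections. We can then pick $0<\tau_1<\tau<\tau_2<L$ with $x(\tau_1)\neq x(\tau_2)$, and $c_{|[\tau_1,\tau_2]}$ is an extremal too. So $c$ is a non-vertical extremal, which is impossible. Thus $c$ is the vertical segment, and 2 is proved.

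Finally, an extremal that enters a region $\{y>10Y\}$ is a straight line along which $y$ increases, and it never comes back. This gives 3.
\end{demo}

\noindent{\bf The geodesics of the universal cover.} If $M$ is modelled on $\SL$, then $X=\Hy^2\times\R$. By proposition \ref{P9}, a geodesic is locally an extremal, hence an extremal, and it is determined by its endpoints. This case is finished.

Let $M$ be a graph manifold. Then $X$ is a locally finite union of truncated copies of $\Hy^2\times\R$, which we still call pieces. They are glued along Euclidean planes, the {\em walls}, and the dual graph is a tree. Near a wall $F$ is flat, so the geodesics are straight lines there. A short arc of a geodesic that lies in a piece is an extremal, by items 2 and 3 of proposition \ref{P9}. Hence a geodesic of $X$ is an extremal in each piece it goes through, and it is determined by its initial velocity.

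\begin{prop}
Two geodesics of $X$ with the same endpoints coincide.
\end{prop}

\begin{demo}
A geodesic that is tangent to a wall is contained in it. A geodesic that enters a piece transversally through a wall cannot leave the piece through the same wall: by proposition \ref{P9}, the only extremal between two points of a wall is the straight segment of this wall. So a geodesic that is not contained in a wall follows a path without backtracking in the dual tree, and meets each wall at most once.

Let $c$ and $c'$ be two geodesics from $p$ to $q$. If no wall strictly separates $p$ from $q$, they lie in a common piece, and $c=c'$ by proposition \ref{P9}.

Otherwise, both cross the separating walls $W_1,\dots,W_N$ in the same order, transversally, and cross no other wall. They go through the same pieces $P_0,\dots,P_N$. Denote their crossing points by $p_j$ and $p_j'$. In $P_j$ the geodesic $c$ joins two points with different projections, so it is a $\lambda_j$-extremal for some $|\lambda_j|<1$. Let $\Phi_j$ be the function $\Phi_{\lambda_j}$ of the piece $P_j$. On the affine space $W_1\times\dots\times W_N$, consider the smooth function
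$$\Phi(z_1,\dots,z_N)=\Phi_0(p,z_1)+\sum_{j=1}^{N-1}\Phi_j(z_j,z_{j+1})+\Phi_N(z_N,q).$$

{\em The function $\Phi$ is convex.} The form $\eta$ is closed on each horoball $\{y\geq2\}$. So in $P_j$ we can choose a gauge in which $\eta$ vanishes near the one or two boundary lines involved. In this gauge $t$ is an affine function on the corresponding walls. Each of these walls projects affinely onto its boundary line, which is a geodesic of $g_{\lambda_j}$. Items 2 and 3 of proposition \ref{P4} then show that every term of $\Phi$ is convex. They also show that $\Phi_0(p,\cdot)$ is not affine on any segment of $W_1$ whose projection to the base of $P_0$ is non-constant.

{\em The point $(p_1,\dots,p_N)$ is critical for $\Phi$.} Let $\xi$ be tangent to $W_j$, with projection $h$ to the base of $P_{j-1}$, and write $\lambda=\lambda_{j-1}$. Near $W_j$ we have $g_\lambda=s^2g$, $|\dot x|_g=s$ and $\theta(\dot c)=\lambda$. By the first variation formula, the derivative of $\Phi_{j-1}$ with respect to its second argument, at $p_j$ and in the direction $\xi$, is
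$$\lambda\,\theta(\xi)+\frac{g_\lambda(\dot x,h)}{|\dot x|_\lambda}=\theta(\dot c)\,\theta(\xi)+g(\dot x,h)=G(\dot c,\xi).$$
In the same way, the derivative of $\Phi_j$ with respect to its first argument is $-G(\dot c,\xi)$. These two terms cancel because $c$ is straight near $p_j$.

So $\Phi$ reaches its minimum at $(p_1,\dots,p_N)$. Item 1 of proposition \ref{P9} gives
$$\ell(c')\geq\Phi(p_1',\dots,p_N')\geq\Phi(p_1,\dots,p_N)=\ell(c).$$
Exchanging the roles of $c$ and $c'$, we get $\ell(c)=\ell(c')$, so both inequalities are equalities.

The first equality implies that $c'$ is a $\lambda_0$-extremal in $P_0$. The second one implies that $\Phi$ is constant on the segment between $(p_j)$ and $(p_j')$. Each of its convex terms is then affine on this segment, and therefore $x(p_1)=x(p_1')$ in $P_0$. Thus, in $P_0$, the paths $c$ and $c'$ are $\lambda_0$-extremals that start from $p$ and lie above the same magnetic geodesic. They have the same initial velocity and the same length, so $c=c'$.
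\end{demo}

Any two points of $X$ are joined by a shortest path, so they are joined by exactly one geodesic. The proof of theorem \ref{T1} is complete.

\section{Proof of the corollaries}

\subsection{Proof of corollary \ref{C2}}
We use the following results of \cite[Chapters 8 and 12]{ECH}, together with the geometrization theorem. The fundamental group of a closed, orientable and aspherical $3$-manifold is automatic, and so has an at most quadratic Dehn function, unless the manifold is modelled on Nil or on Sol. In these two cases the Dehn function is respectively cubic and exponential. Hence the condition on the Dehn function is equivalent to property 3 of theorem \ref{T1}.

\subsection{Proof of corollary \ref{C3}}
Let $V$ be the unit tangent bundle of a closed orientable surface of genus $2$. It is modelled on $\SL$, so theorem \ref{T1} gives a continuous Finsler metric $F$ without conjugate points on $V$. We equip $V\times\T^{n-3}$ with $\sqrt{F^2+|\cdot|^2}$, where $|\cdot|$ is a flat metric. A geodesic of such a product projects to each factor as a geodesic travelled with constant speed, possibly zero (see \cite[I.5.3]{BH}). So this metric has no conjugate points.

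Let $\gamma$ be the class of the fiber of $V$; it is central. If $\gamma$ virtually split off, some finite index subgroup of $\pi_1(V)$ containing $\gamma$ would have a homomorphism to $\Z$ that does not vanish on $\gamma$. But such a subgroup is the fundamental group of a circle bundle with non-zero Euler number over a closed orientable surface, and the fiber of this bundle is a torsion class in homology.

Finally, theorem A of \cite{IK} states that every non-trivial element of the fundamental group of a closed $C^\infty$ Riemannian manifold without conjugate points virtually splits off. Hence $V\times\T^{n-3}$ has no such metric.

\end{document}
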